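\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{maintheorem*}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\sslash}{\mathbin{/\mkern-6mu/}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\XX}{\mathcal{X}}

\title{K-moduli of pure states of three qudits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $m\geqslant 3$, we show that the GIT quotient of divisors of degree $(1,1,1)$ in $(\PP^{m-1})^3$ is a connected component of the K-moduli space. We also show that every smooth divisor of degree $(1,\ldots,1)$ in $(\PP^{m-1})^k$ is K-stable, provided that $k\geqslant 3$ and its dimension is at least three.
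\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

A pure state of $k$ qudits, each with $m$ levels, is a non-zero multilinear form $f$ on $(\CC^m)^k$ up to scaling. It defines a divisor
$$
X_f=\{f=0\}\subset Y=(\PP^{m-1})^k
$$
of dimension $n=k(m-1)-1$. If $X_f$ has klt singularities, it is a Fano variety of index $m-1$. The group $\Gamma=\operatorname{SL}_m(\CC)^k\rtimes\mathfrak{S}_k$ acts on the space $V$ of all such forms. Thus, there are two candidates for a compact moduli space of these divisors: the GIT quotient $\PP(V)^{\operatorname{ss}}\sslash\Gamma$, and a component of the K-moduli space of Fano varieties \cite{LiuXuZhuang,Xu}.

For $k=2$, a smooth $X_f$ is homogeneous, and a normal singular one is K-unstable \cite{Saito}. For four qubits, that is $(k,m)=(4,2)$, Belousov and Loginov \cite{BelousovLoginov} proved that all smooth $X_f$ are K-stable. Cheltsov, Fedorchuk, Fujita and Kaloghiros \cite{CFFK} then showed that the K-moduli space of these 3-folds is a weighted blow up of the GIT quotient. Their proof uses normal forms of four-qubit states and computations with Zariski decompositions, which are not available for large $k$ or $m$.

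In this paper, we solve the moduli problem for three qudits in all dimensions.

\begin{maintheorem*}
Suppose that $k=3$ and $m\geqslant 3$. Then
\begin{itemize}
\item $X_f$ is a K-semistable (respectively, K-polystable, K-stable) Fano variety if and only if $f$ is GIT semistable (respectively, polystable, stable);
\item every K-semistable limit of smooth divisors of degree $(1,1,1)$ in $(\PP^{m-1})^3$ is again a divisor of degree $(1,1,1)$ in $(\PP^{m-1})^3$;
\item $[\PP(V)^{\operatorname{ss}}/\operatorname{Aut}(Y)]$ is a connected component of the K-moduli stack, and $\PP(V)^{\operatorname{ss}}\sslash\Gamma$ is a connected component of the K-moduli space.
\end{itemize}
\end{maintheorem*}

This component has dimension $m^3-3m^2+2$ and parametrises Fano varieties of dimension $3m-4$. For $m=3$, it is $\PP(1,2,3)$, see Corollary~\ref{corollary:qutrits}.

We also solve the Calabi problem for any number of qudits.

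\begin{theorem}
\label{theorem:smooth}
Suppose that $k\geqslant 3$, $m\geqslant 2$ and $(k,m)\ne(3,2)$. Then every smooth divisor of degree $(1,\ldots,1)$ in $(\PP^{m-1})^k$ is K-stable. In particular, it admits a K\"ahler--Einstein metric.
\end{theorem}

The excluded case is the sextic del Pezzo surface, which is K-polystable. Recall that $X_f$ is smooth exactly when the hyperdeterminant of $f$ does not vanish \cite[Chapter~14]{GKZ}.

\begin{remark}
By \cite{KempfNess} and \cite[Theorem~1.6]{LiuXuZhuang}, Main Theorem has the following meaning for three qudits. The variety $X_f$ admits a (weak) K\"ahler--Einstein metric if and only if the orbit of $f$ contains a state whose three reduced density matrices are scalar. This applies, for example, to the matrix multiplication form $\operatorname{tr}(xyz)$ and to the Cartan 3-form of a simple Lie algebra.

Main Theorem fails for every $k\geqslant 4$, because a product of semistable forms in disjoint groups of variables is semistable and reducible. We do not describe the boundary of the K-moduli space in these cases.
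\end{remark}

The closest results known in all dimensions concern Picard rank one. K-stability agrees with GIT stability for intersections of two quadrics \cite{SpottiSun} and for cubic hypersurfaces. For cubics, see \cite{LiuXu,Liu} in dimensions three and four, and the account in \cite{LiuXuQuartics} of the recent work of Kong--Shen--Zhao--Zhao and Pan--Wu in higher dimensions.

We follow the moduli continuity method of these papers. As in the treatment of cubics in \cite{LiuXuQuartics}, we use semistability of the tangent sheaf to control the linear systems on a limit. We make no use of local volumes. They are replaced by Theorem~\ref{theorem:wronskian}, which bounds the $\beta$-invariant of any valuation in terms of the $k$ partial differentials of $f$. That bound comes from a Wronskian at the generic point. For a different use of jets at a general point in the study of K-semistable Fano manifolds, see \cite{LyuZhang}.

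We proceed as follows. Section~\ref{section:geometry} contains the set-up and two properties of K-polystable limits. The Wronskian estimate is obtained in Section~\ref{section:wronskian}, and Theorem~\ref{theorem:smooth} is deduced from it in Section~\ref{section:smooth}. In Section~\ref{section:degenerations}, we compare the estimate with GIT stability for $k=3$. Main Theorem is proved in Section~\ref{section:K-moduli}.

\section{Divisors of degree $(1,\ldots,1)$ in $(\PP^{m-1})^k$}
\label{section:geometry}

We assume throughout that $k\geqslant 3$ and $m\geqslant 2$. Set $\Gamma_0=\operatorname{SL}_m^k$, and write $s_+=\max\{s,0\}$.

\subsection{Vertical valuations}
Let $\OO$ be the local ring of a smooth complex curve at a closed point, let $t$ be a uniformiser, and let $F$ be the fraction field. Fix a geometrically irreducible form $f\in V\otimes F$. Set $X=\{f=0\}\subset Y_F$ and $K=F(X)$.

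We call a valuation $v$ of $K$ \emph{vertical} if it is the order of vanishing along a multiplicity one component of the special fibre of a normal model of $X$ over $\OO$. Then $v(t)=1$, and the valuation ring $\OO_v$ is essentially smooth over $\OO$. So $\Omega_{\OO_v/\OO}$ is a lattice in $\Omega_{K/F}$. For a tensor $\xi$ built from $\Omega_{K/F}$ or from $K^m$, let $v(\xi)$ be the largest $j$ such that $t^{-j}\xi$ is integral. Differential forms satisfy
$$
v(\xi\wedge\xi')\geqslant v(\xi)+v(\xi'),\qquad v(d\xi)\geqslant v(\xi).
$$

Let $x_1,\ldots,x_k\in\OO_v^m$ be homogeneous coordinates of the generic point of $X$, scaled so that one entry of each $x_i$ equals $1$. For $z\in K^r$, put
$$
\omega(z)=\sum_{a=1}^r(-1)^{a-1}z_a\,dz_1\wedge\cdots\wedge\widehat{dz_a}\wedge\cdots\wedge dz_r.
$$
We set
$$
\omega_X=\operatorname{Res}\frac{\omega(x_1)\wedge\cdots\wedge\omega(x_k)}{f}\in\Omega^n_{K/F},\qquad A(v)=v(\omega_X).
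$$

Let $R_d$ be the space of forms of degree $(d,\ldots,d)$ over $F$. Set $H_d=R_d/fR_{d-1}$ and $N_d=\dim H_d$. The monomial bases of $R_d$ and $R_{d-1}$ determine a generator $\delta_d$ of $\det H_d$, up to sign. We view $s\in H_d$ as the element $s(x_1,\ldots,x_k)$ of $K$, and define
$$
S_d(v)=\frac{1}{dN_d}\sup\Big\{\sum_j v(s_j)\ \Big|\ s_1\wedge\cdots\wedge s_{N_d}=\delta_d\Big\},\qquad
\beta(v)=A(v)-(m-1)\limsup_{d\to\infty}S_d(v).
$$
Multiplying $x_i$ by $\lambda\in K^*$ adds $(m-1)v(\lambda)$ to $A(v)$ and $v(\lambda)$ to $S_d(v)$. It follows that $\beta(v)$ is invariant under coordinate changes in $\Gamma_0(F)$.

\begin{remark}
\label{remark:constant}
Suppose that $f\in V$ and that $X_f$ is klt. The central fibre of a special test configuration of $X_f$ gives a vertical valuation $v$, with $F=\CC(t)$. It is the Gauss extension of its restriction to $\CC(X_f)$, and $A(v)$ is the log discrepancy of this restriction \cite[\S4]{BHJ}. Hence $\beta(v)$ is the usual $\beta$-invariant, which is a positive multiple of the Donaldson--Futaki invariant \cite{Fujita}.

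By \cite{LiXu}, the variety $X_f$ is K-semistable if $\beta(v)\geqslant 0$ for all such $v$. If it is K-semistable but not K-stable, then it has a non-trivial special test configuration with $\beta(v)=0$ and K-polystable central fibre \cite{LiWangXu}.
\end{remark}

\subsection{Limits}
Now suppose that $X$ is smooth. Let $\XX\to\operatorname{Spec}\OO$ be a $\mathbb{Q}$-Gorenstein family of Fano varieties with generic fibre $X$ and K-polystable special fibre $X_0$, and let $v=\operatorname{ord}_{X_0}$.

The first lemma is a form of the known fact that K-semistable fillings minimise the CM degree (see \cite{Xu}). We prove it in our notation.

\begin{lemma}
\label{lemma:minimising}
If $f\in V\otimes\OO$ has non-zero irreducible reduction, then $\beta(v)\leqslant 0$.
\end{lemma}

\begin{proof}
Let $u$ be the vertical valuation given by the special fibre of $\{f=0\}\subset Y_\OO$, and let $a$ be its log discrepancy with respect to $(\XX,X_0)$. Take a sufficiently divisible $e$, and put $d=(m-1)e$. An element $s\in H_d$ gives a section $\sigma=s\,\omega_X^{-e}$ of $-eK_X$, with $v(\sigma)=v(s)-eA(v)$. If $s$ has coefficients in $\OO$, then $u(\sigma)\geqslant 0$.

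By the theorem on elementary divisors, there is a basis $(s_j)$ of $H_d$ with coefficients in $\OO$ and wedge product $\delta_d$, such that the sections $\sigma_j'=t^{-v(\sigma_j)}\sigma_j$ form a basis of $H^0(\XX,-eK_{\XX/\OO})$. Set
$$
D=\frac{1}{eN_d}\sum_j\operatorname{div}(\sigma_j').
$$
Then $D|_{X_0}$ is a basis type divisor. Since $X_0$ is K-semistable, there are numbers $c_e\to 1$ such that $(X_0,c_eD|_{X_0})$ is log canonical \cite{BlumJonsson}. By inversion of adjunction, $a\geqslant c_eu(D)$.

A local generator $\tau$ of $-eK_{\XX/\OO}$ at the centre of $u$ satisfies $u(\tau)=-ea$. Therefore
$$
\frac{a}{c_e}\geqslant u(D)\geqslant a-\frac{1}{eN_d}\sum_jv(\sigma_j)\geqslant a+A(v)-(m-1)S_d(v).
$$
Now let $e\to\infty$.
\end{proof}

We will often use the following condition on a vertical valuation and a choice of coordinates:
\begin{equation}
\label{star}\tag{$\bigstar$}
\text{for every $i$, the reduction of $x_i$ modulo $t$ is the generic point of $\PP^{m-1}_\CC$.}
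\end{equation}

\begin{lemma}
\label{lemma:dominant}
If the residues of the entries of $x_i$ are linearly independent over $\CC$, then the map $\varphi\colon X_0\dashrightarrow\PP^{m-1}$ that they define is dominant. Consequently, \eqref{star} holds after a finite base change and a coordinate change in $\Gamma_0(F)$.
\end{lemma}

\begin{proof}
We compute degrees on $X_0$ with respect to $(-K_{X_0})^{n-1}$, and write $\mathrm{vol}=(-K_X)^n$. Let $M$ be the movable divisor that defines $\varphi$. The hyperplane classes of the $k$ factors have the same anticanonical degree on $X$, and $-K_X$ is $m-1$ times their sum. So each has degree $\mathrm{vol}/(n+1)$. The specialisation of the $i$-th one is $M$ plus an effective divisor, which gives $\deg M\leqslant\mathrm{vol}/(n+1)$.

Suppose that the image of $\varphi$ has dimension $e<m-1$. It spans $\PP^{m-1}$, so $e\geqslant 1$ and its degree is at least $2$. Let $Z$ be a resolution of the image, and let $H$ be the pull-back of a hyperplane. Cutting $Z$ by $e-1$ general hyperplanes gives a smooth curve $C$. By Kawamata--Viehweg vanishing, the restriction
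$$
H^0(Z,K_Z+eH)\to H^0(C,K_C+H)
$$
is surjective, and the target is non-zero because $H\cdot C\geqslant 2$. Thus the subsheaf of $\Omega^{[1]}_{X_0}$ given by $\varphi^*\Omega_Z$ has rank $e$ and degree at least $-e\deg M\geqslant-e\,\mathrm{vol}/(n+1)$.

On the other hand, $X_0$ is K\"ahler--Einstein \cite[Theorem~1.6]{LiuXuZhuang}, so its tangent sheaf is slope semistable with respect to $-K_{X_0}$ by \cite[Theorem~A]{DGP}; see \cite{XuZhuang} for an algebraic proof. Hence this subsheaf has degree at most $-e\,\mathrm{vol}/n$, a contradiction.

For the last assertion, consider the $F$-span of the entries of $x_i$. Its elements of non-negative valuation form a lattice, and any basis of this lattice has linearly independent residues. After a base change, the corresponding matrix is a scalar multiple of a matrix of determinant one.
\end{proof}

\section{A Wronskian estimate}
\label{section:wronskian}

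Let $v$ be any vertical valuation, and write $A=A(v)$. For each $i$, consider
$$
\ell_i=f(x_1,\ldots,x_{i-1},\,\cdot\,,x_{i+1},\ldots,x_k)\in(K^m)^\vee,\qquad
\theta_i=\ell_i(dx_i)\in\Omega_{K/F}.
$$
Then $\ell_i\ne0$, $\ell_i(x_i)=0$ and $\theta_1+\cdots+\theta_k=0$. Set
$$
w_i=v(\theta_i),\qquad \Theta=v(\theta_1\wedge\cdots\wedge\theta_{k-1}).
$$
If \eqref{star} holds, then $w_i=v(\ell_i)$, because the differentials of the non-constant entries of $x_i$ are independent modulo $t$.

\begin{theorem}
\label{theorem:wronskian}
One has
\begin{equation}
\label{equation:general}
\beta(v)\geqslant\frac{(k-1)A-(m-1)\Theta}{km}.
\end{equation}
If $k=3$ and $m\geqslant 3$, there is a constant $\nu>0$ depending only on $m$ such that
\begin{equation}
\label{equation:three}
\beta(v)\geqslant\frac{2}{3m}\big(A-(m-1)\overline{w}\big)+\nu\big(\Theta-2\overline{w}\big),
\qquad\text{where }\ \overline{w}=\frac{w_1+w_2+w_3}{3}.
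\end{equation}
\end{theorem}

Let $u_i$ be a coordinate with $u_i(x_i)=1$. Complete $u_i,\ell_i$ to a basis of $(K^m)^\vee$ by linear forms $y_{i,1},\ldots,y_{i,m-2}$ that vanish at $x_i$. Let $D\in K^*$ be the product of the determinants of these $k$ bases, and put $\zeta_{i,j}=y_{i,j}(dx_i)$. By the definition of the residue,
\begin{equation}
\label{equation:volume}
\theta_1\wedge\cdots\wedge\theta_{k-1}\wedge\bigwedge_{i,j}\zeta_{i,j}=\pm D\,\omega_X.
\end{equation}
In particular, the span $W$ of the forms $\theta_i$ has dimension $k-1$.

In the new variables, we have
$$
f=\sum_i\ell_i\prod_{j\ne i}u_j+\big(\text{terms of degree at least $2$ in the variables $\ell_i$, $y_{i,j}$}\big).
$$
So $u_1\cdots u_{k-1}\ell_k$ is the leading term of $f$ for a suitable monomial order. Call a monomial of degree $(d,\ldots,d)$ \emph{standard} if it is not divisible by this term. Put
$$
E_d=\frac{d\dim R_d-(d-1)\dim R_{d-1}}{m},\qquad T_d=kE_d-\dim R_{d-1}.
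$$
The standard monomials form a basis of $H_d\otimes K$ with wedge product $\pm D^{E_d}\delta_d$. In their product, each $y_{i,j}$ has exponent $E_d$, and the total degree in $\ell_1,\ldots,\ell_k$ is $T_d$.

Write a standard monomial as $y^\alpha\ell^c$, omitting the variables $u_i$. Then $c_i\leqslant a_i$, where $a=a(\alpha)$ is given by $a_i=d-\sum_j\alpha_{i,j}$. Let
$$
U_a=\operatorname{span}\big\{\theta^c\ |\ c_i\leqslant a_i\text{ for all }i\big\}\subset\operatorname{Sym}W.
$$
If a polynomial of degree at most $a_i$ in each $\ell_i$ is divisible by $\sum\ell_i$, then the quotient has degree at most $a_i-1$ in each $\ell_i$. Hence, for fixed $\alpha$, the products $\theta^c$ that come from standard monomials form a basis of $U_a$. Denote their wedge product by $\det U_a$.

\begin{lemma}
\label{lemma:wronskian}
One has $dN_dS_d(v)\leqslant E_d(A-\Theta)+\sum_\alpha v(\det U_{a(\alpha)})$.
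\end{lemma}

\begin{proof}
Choose $g_1,\ldots,g_n\in\OO_v$ whose differentials form a basis of $\Omega_{\OO_v/\OO}$. Taylor expansion at the tautological $K$-point of $X$ is a $K$-linear map
$$
J\colon H_d\otimes K\to K[[dg_1,\ldots,dg_n]],\qquad
J(s)=\sum_I\frac{1}{I!}\frac{\partial^{|I|}s}{\partial g^I}\,(dg)^I\quad\text{for }s\in H_d.
$$
The derivations $\partial/\partial g_j$ preserve $\OO_v$ and kill $t$. So, if $s_1\wedge\cdots\wedge s_{N_d}=\delta_d$, every coefficient of the Wronskian $J(s_1)\wedge\cdots\wedge J(s_{N_d})$ has valuation at least $\sum v(s_j)$.

We compute this Wronskian in the basis of standard monomials. The series $J(y^\alpha\ell^c)$ begins with $\zeta^\alpha\theta^c$, and these initial forms are linearly independent. Thus the part of lowest total degree of the Wronskian is $\pm D^{-E_d}\bigwedge\zeta^\alpha\theta^c$, and
$$
dN_dS_d(v)\leqslant v\Big(\bigwedge\zeta^\alpha\theta^c\Big)-E_dv(D).
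$$

Number the forms $\zeta_{i,j}$ as $\zeta_1,\ldots,\zeta_r$. Extend a basis of $W\cap\Omega_{\OO_v/\OO}$ to a basis of $\Omega_{\OO_v/\OO}$ by elements $\epsilon_1,\ldots,\epsilon_r$ such that $\zeta_j\equiv\lambda_j\epsilon_j$ modulo $W$ and $\epsilon_1,\ldots,\epsilon_{j-1}$, for some $\lambda_j\in K^*$. By \eqref{equation:volume},
$$
\sum_jv(\lambda_j)=A+v(D)-\Theta.
$$
The part of $\bigwedge\zeta^\alpha\theta^c$ of lexicographically highest multidegree in $\epsilon_r,\ldots,\epsilon_1$ is $\bigwedge(\lambda\epsilon)^\alpha\theta^c$. Hence
$$
v\Big(\bigwedge\zeta^\alpha\theta^c\Big)\leqslant E_d\sum_jv(\lambda_j)+\sum_\alpha v(\det U_{a(\alpha)}).
$$
The last three displays give the lemma.
\end{proof}

Since $\dim R_d$ is a polynomial in $d$ of degree $n+1=k(m-1)$, we have
\begin{equation}
\label{equation:limits}
\lim_{d\to\infty}\Big(1-(m-1)\frac{E_d}{dN_d}\Big)=\lim_{d\to\infty}\frac{E_d-\dim R_{d-1}}{dN_d}=\frac{k-1}{km}.
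\end{equation}

\begin{proof}[Proof of \eqref{equation:general}]
Let $W_\CC$ be the complex span of the forms $\theta_i$. It is the standard irreducible representation of $\mathfrak{S}_k$. Each homogeneous component $U_{a,e}\subset\operatorname{Sym}^eW$ of $U_a$ is defined over $\CC$. Consider the vector
$$
\psi=\bigotimes_{\alpha,e}\det U_{a(\alpha),e},
$$
which lies in a polynomial representation of $\operatorname{GL}(W_\CC)$ of degree $T_d$.

Fix an $\mathfrak{S}_k$-invariant Hermitian metric on $W_\CC$. The moment map of $\operatorname{SU}(W_\CC)$ at $[\psi]$ is the sum of the moment maps of the factors. These are permuted by $\mathfrak{S}_k$, so the sum vanishes by Schur's lemma. By \cite{KempfNess}, some non-constant homogeneous $\operatorname{SL}(W_\CC)$-invariant polynomial does not vanish at $\psi$. If its degree is $q$, then its value on the coordinates of $\psi$ in a basis of $W\cap\Omega_{\OO_v/\OO}$ has valuation $qT_d\Theta/(k-1)$. Hence $v(\psi)\leqslant T_d\Theta/(k-1)$. Now Lemma~\ref{lemma:wronskian} gives
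$$
dN_dS_d(v)\leqslant E_dA+(E_d-\dim R_{d-1})\frac{\Theta}{k-1},
$$
and we conclude by \eqref{equation:limits}.
\end{proof}

\begin{proof}[Proof of \eqref{equation:three}]
Here $\dim W=2$. Put $|a|=a_1+a_2+a_3$. For $0\leqslant e\leqslant|a|$, set $p_i=(e-|a|+a_i)_+$ and $l=e-p_1-p_2-p_3$. We claim that
$$
U_{a,e}=\theta_1^{p_1}\theta_2^{p_2}\theta_3^{p_3}\cdot\operatorname{Sym}^lW.
$$
The inclusion $\subseteq$ is clear. It is an equality because
$$
\sum_e(l+1)=\binom{|a|+2}{2}-\sum_i\binom{a_i+1}{2}=\prod_i(a_i+1)-\prod_ia_i=\dim U_a.
$$
Therefore $v(\det U_{a,e})=(l+1)\sum p_iw_i+\binom{l+1}{2}\Theta$.

Put $Q_d=\sum_{\alpha,e}\binom{l+1}{2}$. By symmetry and a count of total degrees, we get
$$
\sum_\alpha v(\det U_{a(\alpha)})=(T_d-2Q_d)\overline{w}+Q_d\Theta.
$$
So Lemma~\ref{lemma:wronskian} reads
$$
dN_dS_d(v)\leqslant E_dA+(E_d-\dim R_{d-1})\overline{w}-(E_d-Q_d)(\Theta-2\overline{w}).
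$$
By \eqref{equation:limits}, it remains to show that $(E_d-Q_d)/(dN_d)$ has a positive limit.

We have $E_d=\sum_\alpha\alpha_{1,1}\dim U_{a(\alpha)}$. Write this as a sum over pairs $(\alpha,j)$ with $1\leqslant j\leqslant\alpha_{1,1}$, and subtract $j$ from $\alpha_{1,1}$. This gives
$$
E_d=\sum_\alpha\sum_{j=0}^{a_1-1}\dim U_{(j,a_2,a_3)}.
$$
Averaging over the three factors, we obtain
$$
E_d=\sum_\alpha\Big(a_1a_2a_3+\frac16\sum_{i\ne j}a_i^2a_j+O(d^2)\Big).
$$
To compute $Q_d$, note that $l=\sum_i\min\{a_i,s\}-s$ for $s=|a|-e$. If $a_1\leqslant a_2\leqslant a_3$, then
$$
\frac12\int_0^{|a|}l^2\,ds=\frac{(a_1+a_2)^3-2a_1^3}{3}+\frac{(a_1+a_2)^2(a_3-a_2)}{2}.
$$
Subtracting, we get $E_d-Q_d=\sum_\alpha\big(\Psi(a)+O(d^2)\big)$, where $\Psi$ is the symmetric function given for $a_1\leqslant a_2\leqslant a_3$ by
$$
\Psi(a)=\frac{a_1(a_2-a_1)(a_3-a_1)}{3}+\frac{(a_1+a_2)(a_3-a_2)^2}{6}\geqslant 0.
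$$
There are $\prod_i\binom{d-a_i+m-3}{m-3}$ multi-indices $\alpha$ with $a(\alpha)=a$. Hence
$$
\lim_{d\to\infty}\frac{E_d-Q_d}{dN_d}
=\frac{\int_{[0,1]^3}\Psi(a)\prod_i(1-a_i)^{m-3}\,da}{\int_{[0,1]^3}(a_1a_2+a_1a_3+a_2a_3)\prod_i(1-a_i)^{m-3}\,da}>0,
$$
as required.
\end{proof}

\section{Smooth divisors}
\label{section:smooth}

Let $f\in V$. For $i\ne j$, let $B_{ij}=(\PP^{m-1})^{k-2}$ be the product of the remaining factors of $Y$. View $f$ as a bilinear form in $x_i$ and $x_j$. Its determinant $\Delta_{ij}$ is a form of degree $(m,\ldots,m)$ on $B_{ij}$. If it is non-zero, we use the same symbol for its divisor.

\begin{proposition}
\label{proposition:criterion}
Suppose that $X_f$ is klt, every $\Delta_{ij}$ is non-zero, and every pair $(B_{ij},\Delta_{ij})$ is log canonical. Then $X_f$ is K-semistable.
\end{proposition}

\begin{proof}
Let $v$ be as in Remark~\ref{remark:constant}. Take $\theta=\sum c_l\theta_l$ with $c_l\in\OO_v$, such that $c_i-c_j$ is a unit for some $i,j$. Write $B=B_{ij}$ and $\Delta=\Delta_{ij}$. The restriction $v_B$ of $v$ to $\CC(B)$ is divisorial or trivial \cite[Lemma~4.1]{BHJ}. We claim that
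\begin{equation}
\label{equation:contact}
(m-1)v(\theta)\leqslant A-A_{B,\Delta}(v_B),
\end{equation}
where $A_{B,\Delta}$ denotes the log discrepancy.

Put $K'=F(B)$ and $\OO'=\OO_v\cap K'$. The rings $\OO'$ and $\OO_v$ have the same uniformiser, so $\OO_v$ is essentially smooth over $\OO'$. Hence the relative residue form $\omega_{X/B}\in\Omega^{2m-3}_{K/K'}$ has valuation $A-A_B(v_B)$.

The image of $\theta$ in $\Omega_{K/K'}$ is $(c_i-c_j)\vartheta$, where $\vartheta$ is the image of $\theta_i$. Thus $v(d\vartheta)\geqslant v(\vartheta)\geqslant v(\theta)$. A linear change of $x_j$ over $K'$ with determinant $\Delta$ identifies the generic fibre of $X\to B$ with the flag variety $\{x_i\cdot x_j=0\}$, and $\vartheta$ with its contact form $x_j\cdot dx_i$. Therefore
$$
\vartheta\wedge(d\vartheta)^{m-2}=c\,\Delta\,\omega_{X/B}
$$
for some $c\in\CC^*$. Taking valuations gives \eqref{equation:contact}.

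Choose a basis of the module $\sum\OO_v\theta_i$ whose elements are multiples of a basis of $W\cap\Omega_{\OO_v/\OO}$. Their valuations add up to $\Theta$, and \eqref{equation:contact} applies to each of them. So $(m-1)\Theta\leqslant(k-1)A$, and $\beta(v)\geqslant0$ by \eqref{equation:general}.
\end{proof}

\begin{lemma}
\label{lemma:plt}
If $X_f$ is smooth and $(k,m)\ne(3,2)$, then each $\Delta_{ij}$ is a prime divisor and $(B_{ij},\Delta_{ij})$ is plt.
\end{lemma}

\begin{proof}
Take $(i,j)=(1,2)$ and drop the indices. Consider the scheme
$$
Z=\big\{(x_2,b)\in\PP^{m-1}\times B\ |\ f(\,\cdot\,,x_2,b)=0\big\}.
$$
A linear relation between the differentials of its $m$ equations at $(x_2,b)$, with coefficient vector $x_1$, would give a singular point $(x_1,x_2,b)$ of $X_f$. So $Z$ is a smooth complete intersection of ample divisors, of dimension $\dim B-1\geqslant 1$. In particular, it is irreducible. Also $K_Z\sim0$, so $Z$ is not uniruled.

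The projection $Z\to\{\Delta=0\}$ is surjective, and its fibres are linear spaces. Hence the general fibre is a point, and $\Delta\ne0$. Over the locus where the matrix has corank one, the projection is an isomorphism of schemes. The remaining fibres have positive dimension, so they lie over a subset of codimension at least two in $\Delta$. Thus $\Delta$ is irreducible and normal. Since $K_Z\sim 0$ and $K_\Delta\sim0$, it has canonical singularities. Now apply inversion of adjunction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:smooth}]
By the two results above, $X_f$ is K-semistable. Suppose it is not K-stable. Let $v$ come from a non-trivial special test configuration with $\beta(v)=0$ and K-polystable central fibre. Then all inequalities at the end of the proof of Proposition~\ref{proposition:criterion} are equalities. In particular,
$$
w_1=\cdots=w_k=\frac{A}{m-1}>0.
$$
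Applying \eqref{equation:contact} to $\theta_i$, we see that $A_{B_{ij},\Delta_{ij}}(v_{B_{ij}})=0$ for all $i\ne j$. By Lemma~\ref{lemma:plt}, the centre of $v$ on $B_{ij}$ is $B_{ij}$ or $\Delta_{ij}$. So its centre on any factor $\PP^{m-1}$ lies in no hyperplane, and \eqref{star} holds by Lemma~\ref{lemma:dominant}. Then $v(\ell_i)=w_i>0$ for all $i$. This means that all partial derivatives of $f$ vanish at the centre of $v$ on $X_f$, which contradicts smoothness.
\end{proof}

\section{K-polystable degenerations}
\label{section:degenerations}

From now on, $k=3$ and $m\geqslant3$. We write $x,y,z$ instead of $x_1,x_2,x_3$. A reducible trilinear form has a linear factor, so it is unstable. Thus semistable forms are irreducible.

Call $f\in V\otimes F$ \emph{normalised} if $I(f)\in\OO$ for every $I\in\CC[V]^{\Gamma_0}$, and $I(f)$ is a unit for some homogeneous $I$ of positive degree. This property is invariant under $\Gamma_0(F)$.

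\begin{theorem}
\label{theorem:inequality}
Suppose that $f$ is normalised, and let $v$ be a vertical valuation satisfying \eqref{star}. Then $\beta(v)\geqslant0$. If $\beta(v)=0$, then $f\in V\otimes\OO$, its reduction $\overline{f}$ is semistable, and one of the following holds:
\begin{enumerate}
\item[(a)] $v$ is the order of vanishing along the special fibre of $\{f=0\}\subset Y_\OO$;
\item[(b)] $m=3$, the form $\overline{f}$ equals $\det(x,y,z)$ in suitable coordinates, $w_1=w_2=w_3>0$, and $\Theta=2w_1$.
\end{enumerate}
\end{theorem}

Since $\theta_1+\theta_2+\theta_3=0$, the two smallest $w_i$ are equal. After permuting the factors, we may assume that
$$
w_1=w_2=w,\qquad w_3=w+\varepsilon,\qquad\varepsilon\geqslant0.
$$
As $\Theta=v(\theta_1\wedge\theta_3)\geqslant w+w_3$, we have
\begin{equation}
\label{equation:Theta}
\Theta-2\overline{w}\geqslant\frac{\varepsilon}{3}.
\end{equation}
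In view of \eqref{equation:three}, we have to show that $A\geqslant(m-1)\overline{w}$.

\subsection{Elementary divisors}
Put $K'=F(y)$ and $\OO'=\OO_v\cap K'$. Choose bases $(e_a)$ and $(g_c)$ of $(\OO')^m$ in which the bilinear form $f(\cdot,y,\cdot)$ is diagonal, with entries $t^{\sigma_1},\ldots,t^{\sigma_m}$. Here $\sigma_1\leqslant\cdots\leqslant\sigma_m\leqslant\infty$ and $t^\infty=0$. By \eqref{star}, we have $\sigma_1=v(f)\leqslant w$. Set
$$
\eta=w-\sigma_1,\qquad \rho_a=(w-\sigma_a)_+,\qquad r(\tau)=\sum_a(\tau-\sigma_a)_+.
$$
The function $r$ is convex. We will bound $A$ from below, and $\overline{w}$ from above, in terms of $r$.

\begin{lemma}
\label{lemma:lower}
One has $A+w_3\geqslant r(w_3)+r(w)-\eta$.
\end{lemma}

\begin{proof}
Write $x=\sum x_ae_a$ and $z=\sum z_cg_c$, so that $f=\sum t^{\sigma_a}x_az_a$. Since $v(\ell_3)=w_3$ and $v(\ell_1)=w$, we have $v(x_c)\geqslant(w_3-\sigma_c)_+$ and $v(z_c)\geqslant\rho_c$ for all $c$.

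Take any $a$ with $v(t^{\sigma_a}x_a)=w_3$, and let $z^{(a)}$ be the vector $(z_c)_{c\ne a}$. By \eqref{star}, the form $\omega(y)$ generates $\Omega^{m-1}_{\OO'/\OO}$. So $A$ is the valuation of the relative residue form
$$
\frac{\omega(x)\wedge\omega(z^{(a)})}{t^{\sigma_a}x_a}\in\Omega^{2m-3}_{K/K'}.
$$
This gives
\begin{equation}
\label{equation:chain}
A+w_3\geqslant\sum_cv(x_c)+\sum_{c\ne a}v(z_c)\geqslant r(w_3)+r(w)-\rho_a\geqslant r(w_3)+r(w)-\eta,
\end{equation}
as claimed.
\end{proof}

For $\sigma\in\mathbb{Z}$, we write $\xi\equiv 0\pmod{t^\sigma}$ if $v(\xi)\geqslant\sigma$. Let $\Lambda\subset(\OO_v^m)^3$ be the module generated by $(x,0,0)$, $(0,y,0)$, $(0,0,z)$ and the vectors $(\partial x,\partial y,\partial z)$, where $\partial$ runs over the $\OO$-derivations of $\OO_v$. By \eqref{star}, each of the three projections $\Lambda\to\OO_v^m$ is surjective.

The next lemma is a version, over a valuation ring, of the classical lemma of Flanders on spaces of matrices of bounded rank \cite{Flanders}.

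\begin{lemma}
\label{lemma:Flanders}
Let $x',z'\in\OO_v^m$. If $f(x',y,\cdot)\equiv 0$ and $f(\cdot,y,z')\equiv 0\pmod{t^\sigma}$, then $f(x',\cdot,z')\equiv0\pmod{t^\sigma}$. The same holds with the factors permuted.
\end{lemma}

\begin{proof}
Apply a derivation $\partial$ to the congruence $f(x',y,z')\equiv0$. The terms containing $\partial x'$ and $\partial z'$ vanish modulo $t^\sigma$, so $f(x',\partial y,z')\equiv0$. The vectors $\partial y$ and $y$ generate $\OO_v^m$.
\end{proof}

\begin{lemma}
\label{lemma:skew}
If $\eta>0$, then $\sigma_2=\sigma_1$. In particular, $r(w)\geqslant2\eta$ in all cases. Moreover, there is a basis $(h_b)$ of $\OO_v^m$ such that the coefficients $f_{abc}=f(e_a,h_b,g_c)$ satisfy
\begin{equation}
\label{equation:coefficients}
v(f_{abc})\geqslant\min\{\sigma_a,\sigma_c\},\qquad
v(f_{abc})\geqslant w-\operatorname{median}(\rho_a,\rho_b,\rho_c).
\end{equation}
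\end{lemma}

\begin{proof}
For $\lambda'=(x',y',z')$ and $\lambda''=(x'',y'',z'')$ in $\Lambda$, set
$$
P(\lambda',\lambda'')=f(x',y'',z),\qquad Q(\lambda',\lambda'')=f(x',y,z''),\qquad R(\lambda',\lambda'')=f(x,y',z'').
$$
Differentiating the congruences $\ell_1\equiv\ell_2\equiv\ell_3\equiv0\pmod{t^w}$, we find that modulo $t^w$
$$
P(\lambda',\lambda'')\equiv-Q(\lambda',\lambda''),\qquad
P(\lambda',\lambda'')\equiv-R(\lambda'',\lambda'),\qquad
Q(\lambda',\lambda'')\equiv-R(\lambda',\lambda'').
$$
So $P$, $-Q$ and $R$ coincide and are skew-symmetric modulo $t^w$. If $\eta>0$, then $t^{-\sigma_1}Q$ reduces to a non-zero skew-symmetric form. Its rank is at least two, so $\sigma_2=\sigma_1$.

The forms $P$, $Q$, $R$ are the pull-backs of $f(\cdot,\cdot,z)$, $f(\cdot,y,\cdot)$, $f(x,\cdot,\cdot)$ along surjective projections. Hence these three matrices have the same elementary divisors modulo $t^w$. For $\sigma\leqslant w$, let $N_i^\sigma$ be the $i$-th projection of the radical of $P$ modulo $t^\sigma$. Two of the three matrices have a free slot in position $i$, and $N_i^\sigma$ is the kernel modulo $t^\sigma$ of both of them in that slot.

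Choose $(h_b)$ from a Smith normal form of $f(x,\cdot,\cdot)$. For $\sigma\leqslant w-\rho_a$, we then have $e_a\in N_1^\sigma$, $h_a\in N_2^\sigma$ and $g_a\in N_3^\sigma$. Applying Lemma~\ref{lemma:Flanders} to the two vectors among $e_a,h_b,g_c$ with the smallest values of $\rho$ gives the second inequality in \eqref{equation:coefficients}. Applying it to $e_a$ and $g_c$ gives the first.
\end{proof}

\subsection{The Hilbert--Mumford inequality}
Suppose that real numbers $p_a,q_b,s_c,\tau$ satisfy $v(f_{abc})+p_a+q_b+s_c\geqslant\tau$ for all $a,b,c$. Then
\begin{equation}
\label{equation:HM}
m\tau\leqslant\sum_a(p_a+q_a+s_a).
\end{equation}
Indeed, our bases have unit determinants and $f$ is normalised, so some invariant of degree $e>0$ takes a unit value on $(f_{abc})$. One of its monomials has valuation at most $0$. In this monomial, every index occurs exactly $e/m$ times in each of the three positions. Adding up the inequalities for its factors gives \eqref{equation:HM}.

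\begin{lemma}
\label{lemma:upper}
For every real $\tau\geqslant w$, one has $m\tau\leqslant2r(\tau)-\frac12r(w)$.
\end{lemma}

\begin{proof}
Put $p_a=s_a=(\tau-\sigma_a)_+-\rho_a/2$ and $q_a=\rho_a/2$. Note that $p_a\geqslant\rho_a/2$. We check the hypothesis of \eqref{equation:HM}, assuming by symmetry that $\sigma_a\leqslant\sigma_c$.

If $\sigma_a>w$, then $p_a=(\tau-\sigma_a)_+$, and the first inequality in \eqref{equation:coefficients} suffices. If $\sigma_a\leqslant w$, then $p_a=\tau-w+\rho_a/2$, so
$$
p_a+q_b+s_c\geqslant\tau-w+\frac{\rho_a+\rho_b+\rho_c}{2}\geqslant\tau-w+\operatorname{median}(\rho_a,\rho_b,\rho_c),
$$
and the second inequality suffices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:inequality}]
For any $\tau\in[w,w_3]$, we have the identity
\begin{multline}
\label{equation:sum}
A-(m-1)\overline{w}=\Big[A+w_3-r(w_3)-r(w)+\eta\Big]+\\
+\Big[2r(\tau)-\frac{r(w)}{2}-m\tau\Big]+\Big[\frac{r(w)}{2}-\eta\Big]+\Xi(\tau),
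\end{multline}
where
$$
\Xi(\tau)=r(w_3)+r(w)-2r(\tau)+m(\tau-w)-\frac{m+2}{3}\varepsilon.
$$
The three brackets are non-negative by Lemmas~\ref{lemma:lower}, \ref{lemma:upper} and \ref{lemma:skew}.

If $m\geqslant4$, take $\tau=w+\varepsilon/2$. By convexity, $\Xi(\tau)\geqslant(m-4)\varepsilon/6\geqslant0$. If $m=3$, let $\tau$ be the point of $[w,w_3]$ nearest to $\sigma_2$. Then $r(\tau)-r(w)=\tau-w$ and $r(w_3)-r(\tau)\geqslant2(w_3-\tau)$, so $\Xi(\tau)\geqslant\varepsilon/3\geqslant0$. In both cases $A\geqslant(m-1)\overline{w}$. Together with \eqref{equation:three} and \eqref{equation:Theta}, this gives $\beta(v)\geqslant0$.

Now suppose that $\beta(v)=0$. Since $\nu>0$, we get $\varepsilon=0$ and $\Theta=2w$. Moreover, all brackets in \eqref{equation:sum} vanish for $\tau=w$. In particular,
$$
A=(m-1)w,\qquad r(w)=2\eta,\qquad mw=3\eta.
$$

\emph{Case $\eta=0$.} Then $A=w=\sigma_1=0$. So $f$ is integral, and $\overline{f}$ is semistable because $f$ is normalised. In the original coordinates, $\ell_3$ has a unit coefficient, say the $a$-th one. Its product with $\omega_X$ is $\pm\omega(x)\wedge\omega(y)\wedge\omega(z^{(a)})$, which therefore generates $\Omega^n_{\OO_v/\OO}$. Hence the residues of the coordinates generate a field of transcendence degree $n$. So the centre of $v$ is the whole of $X_{\overline{f}}$, and (a) holds.

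\emph{Case $\eta>0$.} Then $\sigma_1=\sigma_2=w-\eta$ and $\sigma_3\geqslant w$. Equality holds throughout \eqref{equation:chain}. So $v(x_3)=\rho_3=0$, and $\rho_a=\eta$ for every $a$ with $v(t^{\sigma_a}x_a)=w$. This excludes $\sigma_3=w$, and hence $\sigma_3\geqslant w+1$.

Give weight $(\eta+1)/2\geqslant1$ to the indices $1$ and $2$ in each of the three positions, and weight $0$ to the other indices. We claim that the hypothesis of \eqref{equation:HM} holds with $\tau=w+1$. If at least two of $a,b,c$ lie in $\{1,2\}$, use $v(f_{abc})\geqslant w-\eta$. If exactly one does, use $v(f_{abc})\geqslant w$. If none does, use $v(f_{abc})\geqslant\sigma_3$. All three bounds follow from \eqref{equation:coefficients}. Thus $m(w+1)\leqslant3(\eta+1)$. Since $mw=3\eta$, we conclude that $m=3$, $w=\eta$ and $\sigma_1=0$.

Again $f$ is integral and $\overline{f}$ is semistable. The matrices $\overline{f}(\cdot,y,\cdot)$ form a three-dimensional space of $3\times3$ matrices of rank at most two. By \cite[Theorem~1.1]{EisenbudHarris}, such a space is either equivalent to the space of skew-symmetric matrices, or is a compression space. The latter means that $\overline{f}$ vanishes on $V'\times\CC^3\times V''$ with $\dim V'+\dim V''=4$, and then $\overline{f}$ is unstable by the Hilbert--Mumford criterion. So $\overline{f}$ is the determinant in suitable coordinates, and (b) holds.
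\end{proof}

\subsection{Collinear triples}
Case (b) leads to the variety of collinear triples of points in the plane,
$$
X_{\det}=\big\{\det(x,y,z)=0\big\}\subset(\PP^2)^3.
$$
It is klt: its singular locus is the diagonal $\PP^2$, along which it is locally the product of a smooth surface and a three-dimensional node. The form $\det$ is semistable by \cite{KempfNess}, since its reduced density matrices are scalar.

\begin{lemma}
\label{lemma:det}
The Fano variety $X_{\det}$ is K-polystable.
\end{lemma}

\begin{proof}
The group $\operatorname{SL}_3(\CC)$ acts diagonally on $X_{\det}$. By \cite{Zhuang}, it is enough to show that $\beta(v)>0$ whenever $v$ comes from a non-trivial equivariant special test configuration. The centre of $v$ is invariant, so \eqref{star} holds. By Theorem~\ref{theorem:inequality}, we only have to exclude case (b).

In that case $w>0$, so the reductions of $x,y,z$ are proportional. We may scale these vectors so that $x\equiv y\pmod t$. They are linearly dependent over $K$, so $z\times x=c\,(y\times z)$ for some $c\in K$, and $c$ is a unit because $w_1=w_2$. We have $\theta_1=(y\times z)\cdot dx$ and $\theta_2=(z\times x)\cdot dy$. Hence
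$$
\theta_1\wedge\theta_2=c\,\theta_1\wedge\big((y\times z)\cdot d(y-x)\big)
$$
has valuation at least $2w+1$. This contradicts $\Theta=2w$.
\end{proof}

\section{K-moduli space}
\label{section:K-moduli}

We keep the assumptions $k=3$ and $m\geqslant 3$, and first identify the K-polystable limits.

\begin{proposition}
\label{proposition:limits}
Let $\XX\to\operatorname{Spec}\OO$ be a $\mathbb{Q}$-Gorenstein family of Fano varieties whose generic fibre is a smooth divisor $\{f=0\}\subset Y_F$, and whose special fibre $X_0$ is K-polystable. Then $X_0\simeq X_{\overline{f}}$ for a semistable form $\overline{f}$ whose image in $\PP(V)^{\operatorname{ss}}\sslash\Gamma$ is the limit of the image of $f$.
\end{proposition}

\begin{proof}
The form $f$ is semistable, since its hyperdeterminant is non-zero. By GIT semistable reduction, we may assume that $f$ is integral with semistable reduction, after a finite base change, a scaling and a coordinate change. Then $f$ is normalised, and $\beta(v)\leqslant0$ for $v=\operatorname{ord}_{X_0}$ by Lemma~\ref{lemma:minimising}. The same is true after any further finite base change, and both properties are invariant under $\Gamma_0(F)$. So, by Lemma~\ref{lemma:dominant}, we may pass to coordinates in which \eqref{star} also holds.

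Now Theorem~\ref{theorem:inequality} shows that $f$ is integral with semistable reduction $\overline{f}$ in the new coordinates too. Let $\XX'=\{f=0\}\subset Y_\OO$. In case (a), the normal schemes $\XX$ and $\XX'$ are isomorphic in codimension one. Both have relatively ample anticanonical divisors, so they are isomorphic. In case (b), the special fibre of $\XX'$ is K-polystable by Lemma~\ref{lemma:det}. It is then isomorphic to $X_0$ by uniqueness of K-polystable limits \cite{BlumXu}.
\end{proof}

Let $\mathcal{M}$ be the stack of K-semistable Fano varieties with the same dimension and anticanonical degree as our divisors. It has a projective good moduli space \cite{LiuXuZhuang,Xu}. Let $U\subset\PP(V)$ be the set of all $f$ such that $X_f$ is a K-semistable Fano variety. It is open by \cite{BlumLiuXu}, and it contains all smooth divisors by Theorem~\ref{theorem:smooth}.

\begin{lemma}
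\label{lemma:open}
The morphism $[U/\operatorname{Aut}(Y)]\to\mathcal{M}$ is an open immersion.
\end{lemma}

\begin{proof}
Let $X=X_f$ with $f\in U$. By the K\"unneth formula, the sheaf $T_Y(-X)$ has no cohomology. So $H^1(X,T_Y|_X)=H^1(Y,T_Y)=0$. Hence the forgetful map from embedded to abstract deformations of $X$ is smooth, and our morphism is smooth.

By the Grothendieck--Lefschetz theorem, $\operatorname{Pic}(X)=\operatorname{Pic}(Y)$. Since $m\geqslant3$, each of the three projections $X\to(\PP^{m-1})^2$ contracts a line. So the nef cone of $X$ is spanned by the three hyperplane classes. Their complete linear systems give the projections to the factors. As in \cite[\S2]{CFFK}, it follows that every isomorphism between two such divisors is induced by a unique automorphism of $Y$. Thus our smooth morphism is fully faithful on $\CC$-points, and so it is an open immersion.
\end{proof}

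\begin{proof}[Proof of Main Theorem]
Let $g$ be a polystable form. Choose a curve in $\PP(V)$ through $g$ whose general point gives a smooth divisor. By Theorem~\ref{theorem:smooth} and properness of the K-moduli space, this family has a K-polystable limit after a base change. By Proposition~\ref{proposition:limits}, the limit is $X_{\overline{f}}$ for a semistable $\overline{f}$ with the same image as $g$ in the GIT quotient.

A one-parameter subgroup of $\Gamma_0$ degenerates $\overline{f}$ to a point in the orbit of $g$. It gives a normal test configuration of $X_{\overline{f}}$ with central fibre $X_g$. The CM line bundle of the universal family over $\PP(V)$ is a multiple of $\OO(1)$, and the weight of $\OO(1)$ at a semistable fixed point is zero. So the Donaldson--Futaki invariant vanishes. Since $X_{\overline{f}}$ is K-polystable, we get $X_g\simeq X_{\overline{f}}$.

Thus every polystable form defines a K-polystable Fano variety. As $U$ is open and invariant, it contains $\PP(V)^{\operatorname{ss}}$. By Lemma~\ref{lemma:open}, the stack $\mathcal{G}=[\PP(V)^{\operatorname{ss}}/\operatorname{Aut}(Y)]$ is open in $\mathcal{M}$.

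Let $X'$ be a point in the closure of $\mathcal{G}$, that is, a K-semistable limit of smooth divisors. Its K-polystable degeneration is also such a limit, so it lies in $\mathcal{G}$ by Proposition~\ref{proposition:limits}. Since $\mathcal{G}$ is open, it contains $X'$. Hence $\mathcal{G}$ is closed, and it is a connected component of $\mathcal{M}$. In particular, $U=\PP(V)^{\operatorname{ss}}$.

K-polystability and GIT polystability both describe the closed points of this stack. K-stability and GIT stability both describe its closed points with finite stabilisers. Finally, by uniqueness of good moduli spaces, the corresponding connected component of the K-moduli space is $\PP(V)^{\operatorname{ss}}\sslash\Gamma$.
\end{proof}

We finish with the case of three qutrits.

\begin{corollary}
\label{corollary:qutrits}
The connected component of the K-moduli space that contains the smooth divisors of degree $(1,1,1)$ in $(\PP^2)^3$ is isomorphic to $\PP(1,2,3)$.
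\end{corollary}

\begin{proof}
The ring $\CC[V]^{\Gamma_0}$ is freely generated by invariants $I_6$, $I_9$, $I_{12}$ of degrees $6$, $9$, $12$, see \cite{BLTV}. They are determined by their values on the forms
$$
\sum_{i\in\mathbb{Z}/3\mathbb{Z}}\big(a\,x_iy_iz_i+b\,x_iy_{i+1}z_{i+2}+c\,x_iy_{i+2}z_{i+1}\big).
$$
On these forms, $I_6$ and $I_{12}$ are symmetric in $a,b,c$, and $I_9$ is alternating. A transposition of two factors exchanges $b$ and $c$. Hence $\CC[V]^\Gamma=\CC[I_6,I_{12},I_9^2]$, and the quotient is $\PP(6,12,18)\simeq\PP(1,2,3)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BelousovLoginov} G.~Belousov, K.~Loginov, \emph{K-stability of Fano threefolds of rank 4 and degree 24}, Eur. J. Math. \textbf{9} (2023).

\bibitem{BlumJonsson} H.~Blum, M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020).

\bibitem{BlumLiuXu} H.~Blum, Y.~Liu, C.~Xu, \emph{Openness of K-semistability for Fano varieties}, Duke Math. J. \textbf{171} (2022).

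\bibitem{BlumXu} H.~Blum, C.~Xu, \emph{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math. \textbf{190} (2019).

\bibitem{BHJ} S.~Boucksom, T.~Hisamoto, M.~Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67} (2017).

\bibitem{BLTV} E.~Briand, J.-G.~Luque, J.-Y.~Thibon, F.~Verstraete, \emph{The moduli space of three-qutrit states}, J. Math. Phys. \textbf{45} (2004).

\bibitem{CFFK} I.~Cheltsov, M.~Fedorchuk, K.~Fujita, A.-S.~Kaloghiros, \emph{K-moduli of pure states of four qubits}, arXiv preprint, December 2024.

\bibitem{DGP} S.~Druel, H.~Guenancia, M.~P\u{a}un, \emph{A decomposition theorem for $\mathbb{Q}$-Fano K\"ahler--Einstein varieties}, C. R. Math. \textbf{362} (2024), arXiv:2008.05352.

\bibitem{EisenbudHarris} D.~Eisenbud, J.~Harris, \emph{Vector spaces of matrices of low rank}, Adv. Math. \textbf{70} (1988).

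\bibitem{Flanders} H.~Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. \textbf{37} (1962).

\bibitem{Fujita} K.~Fujita, \emph{A valuative criterion for uniform K-stability of $\mathbb{Q}$-Fano varieties}, J. Reine Angew. Math. \textbf{751} (2019).

\bibitem{GKZ} I.~Gelfand, M.~Kapranov, A.~Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem{KempfNess} G.~Kempf, L.~Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. \textbf{732} (1979).

\bibitem{LiWangXu} C.~Li, X.~Wang, C.~Xu, \emph{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc. \textbf{34} (2021).

\bibitem{LiXu} C.~Li, C.~Xu, \emph{Special test configuration and K-stability of Fano varieties}, Ann. of Math. \textbf{180} (2014).

\bibitem{LiuXuQuartics} K.~Liu, H.~Xu, \emph{K\"ahler--Einstein metrics on quartic hypersurfaces}, arXiv:2611.38927.

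\bibitem{Liu} Y.~Liu, \emph{K-stability of cubic fourfolds}, J. Reine Angew. Math. \textbf{786} (2022).

\bibitem{LiuXu} Y.~Liu, C.~Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. \textbf{168} (2019).

\bibitem{LiuXuZhuang} Y.~Liu, C.~Xu, Z.~Zhuang, \emph{Finite generation for valuations computing stability thresholds and applications to K-stability}, Ann. of Math. \textbf{196} (2022).

\bibitem{LyuZhang} K.~Lyu, K.~Zhang, \emph{Quantized volume comparison for Fano manifolds, II}, arXiv:2608.17397.

\bibitem{Saito} S.~Saito, \emph{K-instability of hyperplane sections of Segre varieties}, arXiv:2407.12412.

\bibitem{SpottiSun} C.~Spotti, S.~Sun, \emph{Explicit Gromov--Hausdorff compactifications of moduli spaces of K\"ahler--Einstein Fano manifolds}, Pure Appl. Math. Q. \textbf{13} (2017).

\bibitem{Xu} C.~Xu, \emph{K-stability of Fano varieties}, Cambridge University Press, 2025.

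\bibitem{XuZhuang} C.~Xu, Z.~Zhuang, \emph{Polystability of the tangent sheaf of K-semistable Fano varieties}, arXiv:2612.20209.

\bibitem{Zhuang} Z.~Zhuang, \emph{Equivariant K-stability and optimal destabilization}, Invent. Math. \textbf{226} (2021).

\end{thebibliography}

\end{document}
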